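\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint,stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\db}{\overline{\partial}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\Area}{\operatorname{Area}}
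\newcommand{\vol}{\mathsf{vol}}
\newcommand{\cur}[1]{\llbracket #1 \rrbracket}

\begin{document}

\title{Gromov Compactness for Associative Submanifolds \\ Modulo Holomorphic Bubbling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a compactness theorem for closed immersed associative submanifolds of bounded volume in a closed $7$-manifold with a $\G$-structure. Nothing is assumed about their topology, their conformal type, or the multiplicity of the limit. Either some rescaled limit is the product of a line with a nonflat algebraic curve in $\C^3$, or a subsequence converges to a finite bubble tree of associatives with isolated conical singularities. In the second case the submanifolds are eventually diffeomorphic to one another.

As an application, we obtain Gromov compactness for associative Smith immersions whose domains vary and degenerate, under a bound on the total Cotton curvature. The nodes of the limit are then modelled on planes, Harvey--Lawson cones, and cones over the Bor\r{u}vka sphere.

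The main step is an $\ep$-regularity theorem near cylindrical cones of arbitrary multiplicity. It rests on the fact that the failure of an associative to be translation invariant is measured by an exact form.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Three features of Gromov's compactness theorem~\cite{Gr} make it possible to count holomorphic curves:
\begin{enumerate}[(i)]
\item The conformal structure of the domain may vary and degenerate.
\item The convergence is smooth away from finitely many points of the limit.
\item At those points, the sequence is described by finitely many bubbles joined by standard necks.
\end{enumerate}

The proposals of Donaldson--Segal~\cite{DoS}, Joyce~\cite{J} and Doan--Walpuski~\cite{DW} call for a similar theorem in $\G$ geometry. Let $\varphi$ be a $\G$-structure on a closed $7$-manifold $M$. An immersed oriented $3$-fold is \emph{associative} if $\varphi$ restricts to its volume form~\cite{HL}. When $d\varphi=0$ its volume is determined by its homology class, so a sequence of homologous associatives subconverges to an integral current. However, this current may have multiplicity and a one-dimensional singular set, and it says little about how the submanifolds degenerate. The deformation and gluing theory of singular associatives~\cite{Be,J} starts from the assumption that the singularities are isolated and conical.

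Cheng--Karigiannis--Madnick~\cite{CKM} proved (ii) and (iii) for \emph{Smith maps}~\cite{Sm}, the weakly conformal parametrizations of associatives, from a \emph{fixed} conformal $3$-manifold. But neither the conformal class nor the topology of an associative is known in advance. Moreover, the critical points of a nonconstant Smith map are isolated~\cite{Ik,Il2}, so such maps cannot describe a cover branched along a knot. Thus one needs to allow (i).

Once the domain varies there is an evident obstruction. If holomorphic curves $\Gamma_j$ in a Calabi--Yau $3$-fold $Y$ develop a node, then the curvature of the associatives $S^1\times\Gamma_j\subset S^1\times Y$ blows up along a circle.

Throughout the paper, $\varphi_j\to\varphi$ is a smoothly convergent sequence of $\G$-structures on $M$, not necessarily closed or coclosed. The maps $u_j\colon\Sigma_j\to M$ are $\varphi_j$-associative immersions of closed $3$-manifolds with uniformly bounded volume.

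\begin{defn}\label{defn:edge}
The sequence $u_j$ has an \textbf{edge bubble} if, along a subsequence, there are points $p_j\in\Sigma_j$ and scales $r_j\to0$ with the following property. In normal coordinates at $u_j(p_j)$, dilated by $r_j^{-1}$, the pointed immersions $(u_j,p_j)$ converge smoothly to a product $\R\times\Gamma\to\R\times\C^3$, where $\Gamma\to\C^3$ is a proper holomorphic immersion onto an irreducible algebraic curve other than a line.
\end{defn}

\textbf{We show that edge bubbles are the only obstruction to Gromov compactness for associatives.}

Earlier results of this kind assume more. Finiteness of topological type is known for minimal submanifolds with bounded volume growth and total curvature~\cite{DZ}, and for $7$-dimensional minimal hypersurfaces of bounded area and index~\cite{Ed}. Compactness theorems for immersions with multiplicity have been proved for stable hypersurfaces by Minter--Xiao~\cite{MX}, and by C.~Li~\cite{Li} for special Lagrangians satisfying an additional scalar stability inequality. A stability inequality of this type bounds $\int|A|^2$, where $A$ is the second fundamental form. No such bound is available to us. For special Lagrangians near certain cylindrical cones of multiplicity one, see Collins--Li~\cite{CL}.

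\subsection{Methods and main results}

\textbf{Methods.} For harmonic maps and Yang--Mills connections, Lin~\cite{Lin} and Tian~\cite{Ti} extract translation invariant bubbles using a bounded energy that is scale invariant in the directions normal to the blow-up locus. Volume does not have this property. A priori, a branch curve could therefore be resolved by a chain of three-dimensional bubbles, or bubbles could accumulate on a Cantor set, without any rescaled limit being a nonflat cylinder.

To exclude this we study $\int|e^\perp|^2$, where $e$ is a constant vector. On an associative in $\R e\times\C^3$ the integrand is the exact form $\real\Omega$. It also controls how far the slices orthogonal to $e$ are from being holomorphic. We follow each slice inwards to a stopping scale, compare it with a holomorphic curve, and apply Stokes's theorem. This shows that the integral cannot concentrate on the axis.

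The resulting blow-up argument is modelled on Simon's analysis of cylindrical tangent cones~\cite{S2} and its extensions to higher multiplicity~\cite{DMS,KW}. Those decay theorems use points of large density along the axis, which a smooth approximating submanifold need not have. Our slice estimates replace that hypothesis. The construction of the tree follows~\cite{AC,Ed}, and the treatment of necks follows~\cite{S1,Im}.

\textbf{Main results.} A \emph{regular cone} is an associative cone in $\R^7$ whose link is a closed immersed surface, possibly disconnected. A \emph{conical associative} in $M$ or $\R^7$ is an associative integral cycle that is smoothly immersed outside a finite set and is smoothly asymptotic to a regular cone at each point of that set. In $\R^7$ we require the same at infinity.

\begin{defn}\label{defn:tree}
The sequence $u_j$ \textbf{converges to a bubble tree} if there is a finite rooted tree, with a conical associative $T_I$ and a finite set $\cS_I$ at each vertex $I$, such that:
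\begin{enumerate}[(a)]
\item At the root, $T_0$ lies in $M$, and $u_j\to T_0$ as currents and smoothly away from $\cS_0$.
\item At every other vertex, $T_I$ lies in $\R^7$ and is not a cone. It is the limit of rescalings of $u_j$, as currents and smoothly away from $\cS_I$.
\item The children of $I$ correspond to the points $x\in\cS_I$. In the coordinates of $I$, the centers and scales of the child satisfy $y_j\to x$ and $r_j\to0$. The child is asymptotic to the tangent cone of $T_I$ at $x$. The neck $\{Rr_j\le|y-y_j|\le R^{-1}\}$ is a normal graph over this cone, whose scale invariant $C^1$ norm tends to zero as $j\to\infty$ and then $R\to\infty$.
\end{enumerate}
\end{defn}

\textbf{Theorem~\ref{thm:main}.} (Compactness modulo holomorphic bubbling.) \emph{If $u_j$ has no edge bubble, then a subsequence converges to a bubble tree, and along this subsequence the manifolds $\Sigma_j$ are all diffeomorphic.}

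In particular, a holomorphic curve must bubble off whenever curvature blows up at infinitely many points along the whole sequence, or the $\Sigma_j$ have infinitely many diffeomorphism types. The theorem applies to special Lagrangians in a Calabi--Yau $3$-fold $Y$, since they are associative in $S^1\times Y$. Its analytic core is the following.

\textbf{Theorem~\ref{thm:epreg}.} ($\ep$-regularity.) \emph{Suppose $u_j$ has no edge bubble. If a rescaled limit has a cylindrical tangent cone at a point, for instance a plane of any multiplicity, then the convergence is smooth near that point.}

The integral $\mathcal{C}(\Sigma,[g])=\int_\Sigma|\mathrm{Cot}_g|\,\vol_g$ of the norm of the Cotton tensor is a conformal invariant of a closed $3$-manifold. For Smith maps, a bound on it can take the place of the genus bound in Gromov's theorem. The Cotton tensor was used to obstruct certain branch points by Iliashenko~\cite{Il1}.

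\textbf{Theorem~\ref{thm:smith}.} (Smith maps with varying domain.) \emph{Associative Smith immersions $u_j\colon(\Sigma_j,[g_j])\to M$ with bounded $3$-energy and bounded $\mathcal{C}(\Sigma_j,[g_j])$ subconverge to a bubble tree. Each component of the link of each neck is a great sphere, a Bor\r{u}vka sphere, or a cover of the Harvey--Lawson torus.}

\begin{rmk}
Pairs of planes and the Harvey--Lawson cone are the point singularities in Joyce's conjectural wall-crossing picture~\cite{J}. We do not prove that edge bubbles are absent for generic $\varphi$, nor that the number of associatives is finite. Unlike in~\cite{CKM}, our maps $u_j$ are assumed to be immersions.
\end{rmk}

\subsection{Organization and notation}

In \S\ref{sec:limits} we collect general facts about blow-up limits. In \S\ref{sec:models} we set up an induction on density. The main estimate is proved in \S\ref{sec:energy}, and the induction is completed in \S\ref{sec:epreg}. The bubble tree is constructed in \S\ref{sec:tree}.

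We use the following notation.
\begin{itemize}\setlength\itemsep{-1mm}
\item $\Theta(x,r)$ is the mass in $B_r(x)$ divided by $\frac43\pi r^3$, and $\Theta(x)$ is the density. A \emph{blow-down} is a tangent cone at infinity.
\item A \emph{union of planes} is a finite sum of affine associative planes, with repetition allowed.
\item $a^\perp$ is the component of a vector $a$ normal to the submanifold or current under discussion.
\item $X\lesssim Y$ means $X\le CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. We pass to subsequences without relabelling.
\end{itemize}

\section{Blow-up limits of associatives}\label{sec:limits}

Nothing in this section requires the absence of edge bubbles.

\subsection{Associatives and holomorphic curves}

A unit vector $e$ gives a splitting $\R^7=\R e\times\C^3$, with coordinates $(t,y)$, in which the standard $\G$-structure is $\varphi_0=dt\wedge\omega+\real\Omega$. Put $v=e^\perp$. On an associative plane,
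\begin{equation}\label{eq:forms}
dt\wedge\omega=(1-|v|^2)\,\vol,\qquad \real\Omega=|v|^2\,\vol,\qquad |dt\wedge\Xi|\lesssim|\Xi|\,|v|
\end{equation}
for every $(2,0)$-form $\Xi$ on $\C^3$. The first two identities hold because $\omega=\iota_e\varphi_0$, while $\iota_v\varphi_0$ vanishes on the plane. The inequality holds because the plane is within $C|v|$ of a plane $\R e\times\ell$, where $\ell$ is a complex line.

A \emph{cylinder} is an associative cycle in $\R^7$ with $v\equiv0$ for some $e$. It is the product of $\R e$ with a positive holomorphic $1$-chain~\cite{Ki}, which is algebraic if the density ratios are bounded~\cite{St}. In particular, a cylindrical cone is a union of planes $\R e\times\ell_i$, and its density is an integer.

Let $(z,y_1,y_2)$ be unitary coordinates with $\Omega=dz\wedge dy_1\wedge dy_2$. For $y\in\C^3$ we write $z(y)$ and $y'=(y_1,y_2)$ for its components. For a graph $y'=\Phi(t,z)$ with small gradient, the associative equation can be solved for $\db\Phi$, and it reduces to $\db\Phi=0$ when $\partial_t\Phi=0$. Hence
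\begin{equation}\label{eq:dbar}
|\db\Phi|\lesssim|\partial_t\Phi|\approx|v|.
\end{equation}
Its linearization is the Dirac equation
\begin{equation}\label{eq:dirac}
2i\,\db V_1=-\partial_t\overline{V_2},\qquad 2i\,\db V_2=\partial_t\overline{V_1},
\end{equation}
whose solutions are harmonic.

\subsection{Blow-up sequences and the curvature scale}

The mean curvature of an associative is a smooth function of its position and tangent plane, determined by the torsion. So the $u_j$ satisfy a uniform monotonicity formula, and their density ratios are bounded.

\begin{defn}
Take a subsequence, scales $r_j\to0$, and charts $\Psi_j\colon B_{R_j}\to M$ with $R_j\to\infty$ and $r_j^{-3}\Psi_j^*\varphi_j\to\varphi_0$ smoothly on compact sets. Let $P_j$ be a union of components of $u_j^{-1}(\Psi_j(B_{R_j}))$, regarded as immersed in $B_{R_j}$. We call $P_j$ a \textbf{blow-up sequence}, and we let $\cF$ be the set of limits of blow-up sequences as currents.
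\end{defn}

The elements of $\cF$ are associative integral cycles with uniformly bounded density ratios. The set $\cF$ is compact and is invariant under translations, dilations and $\G$. Because of the calibration, convergence as currents implies convergence as varifolds, and hence convergence of supports.

Let $T$ be an element of $\cF$ or a term of a blow-up sequence. If $T$ is a finite sum of smooth embedded sheets near $y\in\spt T$, let $|A|(y)$ be the largest norm of their second fundamental forms at $y$. Otherwise put $|A|(y)=\infty$. The \textbf{curvature scale} is
\[
\rho(x)=\rho_T(x)=\inf_{y\in\spt T}\big(|x-y|+|A|(y)^{-1}\big).
\]
It is $1$-Lipschitz, or identically infinite for a union of planes. We call $y\in\spt T$ a \textbf{core point} if $\rho(y)=|A|(y)^{-1}<\infty$. Any point attaining a finite infimum is a core point, so there is a core point $y$ with $|x-y|+\rho(y)=\rho(x)$.

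Where $\rho$ is bounded below along a sequence, a subsequence converges smoothly as immersions. This has two consequences. First, if $P_j\to T$, then $\limsup\rho_{P_j}\le\rho_T$. Second,
\begin{equation}\label{eq:core}
\text{if $0$ is a core point and $\rho(0)\approx1$ along a sequence, then the limit is not a union of planes.}
\end{equation}
Finally, for $T\in\cF$ the field $v$ solves the Jacobi equation. Thus for $0<r\le\rho(x)$,
\begin{equation}\label{eq:jacobi}
|v|^2(x)\lesssim r^{-3}\int_{B_r(x)}|v|^2\,d\|T\|.
\end{equation}

\subsection{Flat limits}

We need Almgren's harmonic approximation in the following form.

\begin{prop}[\cite{DS2,DMS}]\label{prop:flat}
Let $T_k\in\cF$ converge to $Q\cur{\pi_0}$, where $\pi_0$ is a plane through $0$. Suppose that $\lambda_k\to0$ and $\int_{B_R}\dist^2(\cdot,\pi_0)\,d\|T_k\|=O(\lambda_k^2)$ for each $R$. Then along a subsequence there is a continuous, locally Dirichlet minimizing, $Q$-valued function $U$ from $\pi_0$ to $\pi_0^\perp$ with the following local properties.
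\begin{enumerate}[(a)]
\item After dilating $\pi_0^\perp$ by $\lambda_k^{-1}$, the supports converge to the graph of $U$, and the pushforwards of $\|T_k\|$ converge to Lebesgue measure lifted to the graph.
\item Over a compact set $K\subset\pi_0$, we have $\limsup\lambda_k^{-2}\int|\vec T_k-\vec\pi_0|^2\,d\|T_k\|\lesssim\int_K|DU|^2$.
\item The average of the values of $U$ solves~\eqref{eq:dirac}.
\end{enumerate}
\end{prop}

\begin{proof}
Theorem~3.2 of~\cite{DMS} bounds the tilt excess, and the squared supremum of the distance to a finite union of parallel planes, by the squared $L^2$ distance to that union. Apply it first to $\pi_0$. The Lipschitz and harmonic approximations of~\cite[Theorems~2.4 and~2.6]{DS2} then give $U$, part (b), and the convergence of measures. Applying it again on small balls, to the planes through the values of $\lambda_kU$ at the center, gives the convergence of supports. The Lipschitz approximations are associative outside a set of measure $o(\lambda_k^2)$. So their averages solve~\eqref{eq:dirac} up to an error $O(\lambda_k^2)$ in $L^1$, which gives (c).
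\end{proof}

A \emph{$Q$-point} of $U$ is a point where all $Q$ values agree. We use these standard facts~\cite{DS1}.
\begin{itemize}\setlength\itemsep{-1mm}
\item Outside a closed set of dimension at most one, $U$ is locally a sum of harmonic sheets. In particular, it has the unique continuation property. Unless $U=Q\cur{f}$ for a single function $f$, the set of $Q$-points has dimension at most one.
\item At a $Q$-point of a nonconstant $U$, subtract the common value. The frequency is then positive and nondecreasing in the radius, and it is constant only if $U$ is homogeneous. Tangent maps are homogeneous, and so are blow-downs when $U$ has polynomial growth.
\item Suppose $U$ is homogeneous and vanishes at $x\neq0$. Its tangent maps at $x$ are invariant in the direction $x$, and their degree is at most that of $U$. Equality holds only if $U$ is itself invariant.
\item If $U$ is homogeneous and \emph{cylindrical}, meaning invariant in one direction, then its degree lies in $\frac1{Q!}\mathbb{Z}$.
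\end{itemize}

\subsection{Necks}

We use the {\L}ojasiewicz--Simon inequality~\cite{S1}. If $L$ is a closed immersed minimal surface in $S^6$, there is $\vartheta\in(0,\frac12]$ such that
\begin{equation}\label{eq:LS}
|\Area(L')-\Area(L)|^{1-\vartheta}\lesssim\|\vec H_{L'}\|_{L^2}
\end{equation}
for all immersions $L'$ that are $C^3$-close to $L$. For great spheres all Jacobi fields are integrable, and one may take $\vartheta=\frac12$.

\begin{lemma}\label{lemma:neck}
The following hold.
\begin{enumerate}[(a)]
\item Let $P_j$ be a blow-up sequence and let $0<s_j\le1$. Suppose that for all choices of $r_j\in[s_j,1]$, every subsequence of $r_j^{-1}P_j$ subconverges to a regular cone, smoothly away from $0$. Then, along a subsequence, $P_j\cap\{s_j\le|x|\le1\}$ is a normal graph over a single regular cone, and all its scale invariant $C^m$ norms tend to zero.
\item Suppose that every blow-down of $T\in\cF$ is a union of planes, with smooth convergence away from $0$. Then for some $\ep>0$, the tangent planes to $T$ at $x$ are within $O(|x|^{-\ep})$ of the planes of a fixed blow-down.
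\end{enumerate}
\end{lemma}

\begin{proof}
(a) After a linear change of coordinates tending to the identity, the metric is Euclidean at $0$. The Euclidean mean curvature of the neck is then $O(\tau)$, with the corresponding scale invariant derivative bounds, where $\tau=\tau_j\to0$. Let $L$ be the link of $\lim P_j$, and put $L_r=r^{-1}(P_j\cap\partial B_r)$. For a large constant $C$ define
\[
G_i=2^{-3i}\int_{P_j\cap\partial B_{2^i}}|x^\top|-\Area(L)+C\tau2^i,\qquad d_i^2=G_{i+2}-G_{i-1}.
\]
By the monotonicity formula, $G_i$ is nondecreasing, and
\[
d_i^2\approx\tau2^i+\int_{2^{i-1}<|x|<2^{i+2}}|x^\perp|^2|x|^{-5}.
\]
This is $o(1)$ uniformly in $i$.

The field $x^\perp$ solves the Jacobi equation up to a scale invariant error $O(\tau|x|)$. So for $r\in[2^i,2^{i+1}]$, both $r\partial_rL_r$ and the mean curvature of $L_r$ are $O(d_i)$ in every $C^m$ norm. Also $G_i=\Area(L_{2^i})-\Area(L)+O(d_i^2)$.

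As long as $L_r$ stays close to $L$, inequality~\eqref{eq:LS} gives $|g|^{1-\vartheta}\lesssim d_i$ for all $g\in[G_{i-1},G_{i+2}]$. Therefore
\[
\sum_i d_i\lesssim\sum_i\int_{G_{i-1}}^{G_{i+2}}|g|^{\vartheta-1}\,dg\lesssim\max_i|G_i|^\vartheta=o(1).
\]
By continuity, $L_r$ stays $o(1)$-close to $L$ for all $r\in[s_j,1]$.

(b) Now $\tau=0$, $\vartheta=\frac12$, and $G_i$ increases to $0$ as $i\to\infty$. The same inequality reads $|G_{i+2}|\lesssim|G_{i-1}|-|G_{i+2}|$. Hence $G_i$ and $d_i$ decay geometrically.
\end{proof}

\section{Induction on the density}\label{sec:models}

\textbf{Note.} From here until the end of \S\ref{sec:construction}, we assume that $u_j$ has no edge bubble.

\begin{thm}[$\ep$-regularity]\label{thm:epreg}
Let $P_j\to T$ be a blow-up sequence. If $T$ has a cylindrical tangent cone at $x$, then $\liminf\rho_{P_j}(x)>0$.
\end{thm}

The proof is by induction on the integer $Q=\Theta_T(x)$, and it ends in \S\ref{sec:completion}. The case $Q=1$ is Allard's theorem~\cite{Al}. Fix $Q\ge2$ and assume the theorem for smaller densities. Let $\cF_Q\subset\cF$ consist of the cycles with density at most $Q$ at infinity.

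\subsection{Cylinders and cones}

\begin{lemma}\label{lemma:induct}
Let $T_k\to T$ be a blow-up sequence or a sequence in $\cF$, and suppose that $T$ has a cylindrical tangent cone at $x$. Then $\liminf\rho_{T_k}(x)>0$ in each of these cases:
\begin{enumerate}[(a)]
\item $\Theta_T(x)<Q$.
\item $\Theta_T(x)=Q$, and in a fixed ball about $x$ each $T_k$ is a sum of two parts with disjoint supports, whose limits both contain $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\rho_{T_k}(x)\to0$. By a diagonal argument we may replace $T_k$ by a blow-up sequence with the same properties. In case (b), keep only a part on which the curvature blows up. Its limit has a cylindrical tangent cone at $x$ of density at most $Q-1$. In either case, dilating about $x$ by factors that tend slowly to infinity gives a blow-up sequence contradicting the inductive hypothesis.
\end{proof}

For a unit vector $e$, define
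\[
E(x,r;e)^2=r^{-3}\int_{B_r(x)}|e^\perp|^2\,d\|T\|,\qquad E(x,r)=\min_eE(x,r;e).
\]

\begin{lemma}\label{lemma:cyl}
The following hold.
\begin{enumerate}[(a)]
\item Every cylinder in $\cF_Q$ is a union of planes.
\item If a blow-up sequence, or a sequence in $\cF$, converges to a noncylindrical cone in $\cF_Q$, then it subconverges smoothly away from the vertex.
\item There is $\ep_0>0$ such that every cone in $\cF_Q$ with vertex $0$ and $E(0,1)\le\ep_0$ is a union of planes.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If the cylinder has a point of density $Q$, then it is a cone by monotonicity, hence a union of planes. Otherwise its blow-up sequence converges smoothly everywhere, by Lemma~\ref{lemma:induct}. A nonflat component of the limiting immersion would be an edge bubble.

(b) Away from the vertex, the tangent cones are cylindrical and have density less than $Q$.

(c) Suppose there are cones that are not unions of planes and have $E(0,1)\to0$. They are regular by (b). If the curvatures of their links are unbounded, rescale at a point of the link where the curvature is largest. This gives a nonflat cylinder in $\cF_Q$, contrary to (a). So the links converge smoothly to a union of great spheres. By Simons's gap theorem~\cite{Ss} they are eventually totally geodesic, a contradiction.
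\end{proof}

Part (a) is the only place where the absence of edge bubbles is used directly.

\subsection{The least degree}

Let $\cB$ be the set of functions $U$ given by Proposition~\ref{prop:flat} for sequences in $\cF_Q$. By diagonal arguments, $\cB$ is closed under locally uniform limits, tangent maps at $Q$-points, and blow-downs. Proposition~\ref{prop:flat}(a) and Lemma~\ref{lemma:induct}(b) show that
\begin{equation}\label{eq:Qpt}
\text{away from the $Q$-points of $U$, $\rho_{T_k}$ is bounded below and the sheets converge smoothly.}
\end{equation}
These sheets solve~\eqref{eq:dirac}. If $U$ is not of the form $Q\cur f$, then Proposition~\ref{prop:flat}(b) also gives
\begin{equation}\label{eq:strong}
\lambda_k^{-1}a^\perp\to-\partial_aU\quad\text{strongly in }L^2_{\mathrm{loc}},\qquad a\in\pi_0.
\end{equation}

Let $\alpha$ be the least degree in $(0,1)$ of a nonzero homogeneous cylindrical element of $\cB$. If there is none, put $\alpha=1$. Thus $\alpha\ge1/Q$. We will prove in \S\ref{sec:nobranch} that $\alpha=1$.

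\begin{lemma}\label{lemma:gap}
The following hold.
\begin{enumerate}[(a)]
\item The frequency of a nonconstant $U\in\cB$ at a $Q$-point is at least $\alpha$.
\item If $\alpha=1$, there is $\beta\in(1,2)$ such that every homogeneous $U\in\cB$ of degree in $[1,\beta]$ is a sum of linear functions.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose a tangent map has degree $b<\alpha$. If $0$ is its only $Q$-point, then by~\eqref{eq:Qpt} its sheets are single-valued harmonic functions on the simply connected set $\R^3\setminus\{0\}$. This is impossible for $0<b<1$. So it has another $Q$-point, where it vanishes because its average is zero. A tangent map there is cylindrical of degree at most $b$, contrary to the definition of $\alpha$.

(b) We may assume that $U$ is not of the form $Q\cur f$. First suppose the degree is one, and subtract the average, which is linear. If $0$ is the only $Q$-point, the sheets are single-valued and hence linear. Otherwise (a) shows that $U$ is cylindrical, and again its sheets are linear.

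Now let $U$ have degree $b\in[1,2)$ and unit norm in $L^2(B_1)$. By (a), $U$ grows at most linearly from each $Q$-point, with a locally uniform constant. Interior estimates on balls free of $Q$-points then bound $DU$ uniformly on $S^2$.

The $Q$-points meet $S^2$ in a closed set $Z$ of dimension zero. Each sheet $\psi$ of $\partial_aU$ is a homogeneous solution of the Dirac equation, so its restriction to $S^2\setminus Z$ is an eigenspinor with bounded eigenvalue. In a fixed local trivialization on $S^2$, this gives $|\db\psi|\lesssim|\psi|$. Hence any complex polynomial in $DU$, summed over the sheets, is bounded and has bounded $\db$ off $Z$. Sets of length zero are removable for such functions, so they are uniformly H\"older continuous. They determine the unordered $Q$-tuple $DU$, which therefore has a uniform modulus of continuity on $S^2$.

If no $\beta$ exists, take such functions $U_k$ with degrees $b_k\downarrow1$ and $b_k>1$. They converge to a sum of linear functions $L_i$ with $L_1\neq0$. By equicontinuity, $DU_k$ converges uniformly on $S^2$. The sum of the sheets of $DU_k$ near $L_1$ is then single-valued, continuous and nonzero on $\R^3\setminus\{0\}$. It solves the Dirac equation off a set of dimension at most one, and hence across it. It is thus harmonic and homogeneous of degree $b_k-1\in(0,1)$, which is impossible.
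\end{proof}

If $\alpha=1$, fix $\beta$ as in Lemma~\ref{lemma:gap}. If $\alpha<1$, put $\beta=\alpha+1/(2\,Q!)$, which is less than $1$.

\subsection{Standard balls}

Define the height and the relative height by
\[
W(x,r)^2=\min_\pi\ r^{-3}\int_{B_r(x)}\dist^2(\cdot,x+\pi)\,d\|T\|,\qquad H(x,r)=W(x,r)/r,
\]
where $\pi$ ranges over associative planes through $0$.

\begin{defn}
Let $T\in\cF_Q$ and $x\in\spt T$. The pair $(x,r)$ is \textbf{$\eta$-standard} for a unit vector $e$ if:
\begin{enumerate}[(S1)]
\item $\rho(x)\le\eta r$;
\item $W(x,Rr)\le2R^\beta\,W(x,r)$ for $1\le R\le1/\eta$;
\item $E(x,r;e)\le\eta H(x,r)$ if $\alpha<1$, and $E(x,r;e)\le\eta$ if $\alpha=1$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lemma:model}
Suppose $(0,1)$ is $\eta_k$-standard for $T_k$ and $e$, with $\eta_k\to0$. Put $W_k=W_{T_k}(0,1)$. Along a subsequence, one of the following holds.
\begin{enumerate}
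\item[(M1)] We have $\alpha=1$, and $T_k$ converges to a cylindrical cone with axis $\R e$ and at least two distinct planes. The convergence is smooth off the axis.
\item[(M2)] We have $T_k\to Q\cur{\pi_0}$. Relative to optimal planes, and with $\lambda_k=W_k$, the limit $U\in\cB$ is nonzero, is homogeneous of degree $\alpha$, and has zero average. If $\alpha=1$, its sheets are linear.
\end{enumerate}
If in case (M2) we have $E(0,1;e)=o(W_k)$, then after rotations fixing $e$ we may use one reference plane $\pi_0=\R e\times\ell$. The sheets of $U$ are then $cz^\alpha$, with $c\in\C^2$.
\end{lemma}

\begin{proof}
The limit has a cylindrical tangent cone at $0$. Its density there is $Q$, by (S1) and Lemma~\ref{lemma:induct}. So the limit is itself a cylindrical cone. If it is not a single plane, then $W(0,R)$ is proportional to $R$, so (S2) forces $\alpha=1$. Lemma~\ref{lemma:induct} then gives (M1).

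Otherwise, by (S2), Proposition~\ref{prop:flat} applies. The limit $U$ has unit norm on $B_1$, and $U(0)=Q\cur0$ by~\eqref{eq:Qpt}. On every ball $B_R$, the best linear approximation to $U$ is the linear part of its average. This vanishes, by Proposition~\ref{prop:flat}(c) and the choice of planes. So (S2) shows that $U$ grows at most like $R^\beta$. Since $\beta<2$, it is not of the form $Q\cur f$.

If $E(0,1;e)=o(W_k)$, write $e=a_k+W_kb_k$ with $a_k$ tangent and $b_k$ normal to the optimal plane. By~\eqref{eq:strong}, the limits satisfy $\partial_aU=b$ on every sheet over $B_1$. Averaging at $0$ gives $b=0$. So $e$ is within $o(W_k)$ of the optimal plane, and $U$ is cylindrical by unique continuation.

In all cases, the choice of $\beta$ now shows that blow-downs of $U$ have degree $\alpha$. By Lemma~\ref{lemma:gap}(a) the frequency is constant, so $U$ is homogeneous. Solutions of~\eqref{eq:dirac} independent of $t$ are holomorphic, which gives the last statement.
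\end{proof}

\begin{cor}\label{cor:standard}
Fix $L\ge8$ and a small $\ep>0$. If $\eta$ is small enough and $(x,r)$ is $\eta$-standard for $e$, then the following hold, with constants depending only on $L$ and $Q$.
\begin{enumerate}[(a)]
\item For $1/L\le s\le L$, the ratio $W(x,sr)/\big(s^\alpha W(x,r)\big)$ is within $\ep$ of $1$. For $1/L\le s\le\frac12$, condition (S2) holds at $(x,sr)$.
\item Suppose also that $E(x,r;e)\le\eta H$, where $H=H(x,r)$. Then $\spt T\cap B_{Lr}(x)$ lies within $CW(x,r)$ of some plane $x+\R e\times\ell$. On the part at distance at least $r/L$ from $x+\R e$, we have $\rho\gtrsim r$, and the tangent planes are within $CH$ of $\R e\times\ell$. If $\alpha<1$, then $H\le\ep$. If $\alpha=1$, that part is $\ep H$-close, in the scale invariant $C^1$ norm, to a union of planes through $x+\R e$ whose largest mutual angle is comparable to $H$.
\end{enumerate}
\end{cor}

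\begin{proof}
Everything except the persistence of (S2) follows from Lemma~\ref{lemma:model} by contradiction. For (S2), use the first statement in (a) when $Rs\le1$. When $Rs\ge1$, we have
\[
W(x,Rsr)\le2(Rs)^\beta W(x,r)\le2R^\beta s^{\beta-\alpha}(1-\ep)^{-1}W(x,sr)\le2R^\beta W(x,sr).\qedhere
\]
\end{proof}

\section{No energy loss along the axis}\label{sec:energy}

\subsection{Overview}

Throughout this section, $(0,1)$ is $\eta_k$-standard for $T=T_k$ and $e$, with $\eta_k\to0$. We suppress $k$, and we assume that
\[
W:=W(0,1)\quad\text{and}\quad D:=E(0,1;e)\quad\text{satisfy}\quad 0<D=o(W).
\]
Implicit constants may depend on the sequence, but not on $k$, the slice, or the radius.

Choose dyadic numbers $\delta=\delta_k\to0$ so slowly that the convergence in Lemma~\ref{lemma:model} still holds, after rescaling, at all scales down to $\delta^2$. In the region $\{|t|\le1,\ \delta^2\le|y|\le1\}$, the current $T$ is a union of graphs, which we call its \textbf{ends}. Each end has its own unitary coordinates $(z,y_1,y_2)$, whose $z$-axis $\ell$ is its \emph{base line}. It is the graph of a function $\Phi(t,z)$ on a $q$-fold cyclic cover, with $q\le Q$, and
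\[
\Phi=W\big(cz^\alpha+o(1)|z|^\alpha\big)
\]
together with derivatives. In case (M1) the base line is the limiting line, $c=0$, and $W\approx1$. In case (M2) all ends have the same coordinate $z$, and we choose $(y_1,y_2)$ on each end so that $c\in\C\times\{0\}$.

\begin{prop}[No energy loss]\label{prop:blowup}
Along a subsequence, $\partial_t\Phi/D$ converges smoothly off the axis to a solution $V$ of~\eqref{eq:dirac} on each end, and $v/D\to-V$ strongly in $L^2(B_{1/4})$. There are $C_0$ and $\gamma\in(0,1)$, depending only on $Q$, such that:
\begin{enumerate}[(a)]
\item If $\alpha<1$, there is $a\in\C$, the same for all ends, with $\fint_{B_r}|V-acz^{\alpha-1}|^2\le C_0$ for all $r\le\frac18$.
\item If $\alpha=1$, then on each end $V$ extends continuously to the axis, and $\|V\|_{C^\gamma(B_{1/8})}\le C_0$.
\end{enumerate}
\end{prop}

Here strong convergence means that no part of the measure $D^{-2}|v|^2\|T\|$ concentrates on the axis. The smooth convergence is immediate from~\eqref{eq:dbar},~\eqref{eq:jacobi} and elliptic estimates. The remaining statements are proved in \S\S\ref{sec:slices}--\ref{sec:stokes}. Put $\kappa=1/(4Q)$.

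\subsection{Following a slice inwards}\label{sec:slices}

\begin{lemma}\label{lemma:descent}
Let $\eta$ be small, let $\eta'$ be much smaller, and let $k$ be large. Let $x=(t,y)$ with $|t|\le\frac12$ and $|y|\le2\eta\delta$. Let $\mu\in\{\frac12,1+\kappa\}$, let $N>0$, and let $\sigma\le\delta$ be dyadic. Suppose that $E(x,r;e)\le Nr^{-\mu}$ for $\sigma\le r\le\frac14$. Suppose also that for every dyadic $r\in(\sigma,\delta]$ we have $x\in\spt T$ and
\[
(\mathrm A_r)\quad Nr^{-\mu}\le\eta'H(x,r),\qquad\qquad(\mathrm B_r)\quad\rho(x)\le\eta r.
\]
Then these pairs $(x,r)$ are $\eta$-standard, and the following hold.
\begin{enumerate}[(a)]
\item The slice of each end at $t$ continues as a graph with small gradient down to $|z-z(y)|=\sigma$. On the circle of radius $r\in[\sigma,\frac1{16}]$ about $z(y)$, we have $|\nabla\Phi|\lesssim H(x,r)$ and $|\db\Phi|\lesssim Nr^{-\mu}$.
\item The remaining inner part of the slice lies in $B_{2\sigma}(x)$. It lies within $CW(x,\sigma)$ of $x+\ell$ for every base line $\ell$.
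\item $W(x,\sigma)\lesssim W\delta^\alpha$. If $\alpha=1$, then $H(x,r)\approx W$ for $\sigma\le r\le\delta$.
\item If $(\mathrm A_\sigma)$ also holds, then $\sigma|A|+|v|\le\eta$ at every point of $\spt T\cap B_{8\sigma}(x)$ where $\rho\ge\eta\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For radii $r\ge\delta$, statements (a)--(c) follow from convergence to the model. So does (S2) at $(x,\delta)$ when $x\in\spt T$, because $x$ is within $2\eta\delta$ of the axis. Corollary~\ref{cor:standard}(a) now shows inductively that the pairs $(x,r)$ are standard, and it gives the first statement in (c).

By Corollary~\ref{cor:standard}(b), on each dyadic annulus about $x$ the slice consists of almost flat, almost radial sheets. These continue the ends. So (a) and (b) follow from~\eqref{eq:dbar} and~\eqref{eq:jacobi} once we control the slopes relative to the base lines.

If $\alpha<1$, the tangent planes turn by $O(H(x,r))$ between the radii $2r$ and $r$. As $r$ decreases, $H(x,r)$ grows geometrically and remains small. So the total turning is $O(H(x,r))$.

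If $\alpha=1$, use polar coordinates $(r,\phi)$ about $z(y)$, and put $p(r)=r^{-1}\fint\Phi e^{-i\phi}\,d\phi$. As long as the end is a graph with small gradient, we have $|p'(r)|\le2r^{-1}\sup|\db\Phi|\lesssim Nr^{-1-\mu}$. Hence $|p(r)-p(\delta)|\lesssim\eta'H(x,r)$. By Corollary~\ref{cor:standard}(b), the slope on the circle of radius $r$ is $p(r)+O(\ep H(x,r))$. So the gradient stays small. Also, the largest angle between the ends changes by only a small fraction of $H(x,r)+H(x,\delta)$. This angle is comparable to $H(x,r)$, so $H(x,r)\approx H(x,\delta)\approx W$.

For (d), note that $E(x,R\sigma;e)\lesssim\eta'$ for $1\le R\le1/(4\delta)$. Fix $\eta$, and let $\eta'\to0$ and $k\to\infty$. Then $\sigma^{-1}(T-x)$ subconverges to a cylinder, which is a union of planes by Lemma~\ref{lemma:cyl}(a). The convergence is smooth near the points in question.
\end{proof}

\subsection{Comparison with holomorphic curves}\label{sec:compare}

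Define the weighted maximal function
\[
N(t)=D+\sup_{0<r\le1}r^{\kappa}\Big(\frac1r\int_{B_1\cap\{|t'-t|<r\}}|v|^2\,d\|T\|\Big)^{1/2}.
\]
Bounding the square of the supremum by a sum over dyadic $r$ gives $\|N\|_{L^2(-1,1)}\lesssim D$. For $x$ in the slice at $t$ with $B_r(x)\subset B_1$, we have $E(x,r;e)\le N(t)r^{-1-\kappa}$.

\textbf{Step One: Stopping.} Let $|t|\le\frac12$, and let $m(t)$ be the minimum of $\rho$ on $\spt T\cap(\{t\}\times\overline B_{1/2})$. If $m(t)\le\eta\delta$, let $x_t$ be a minimizer, chosen measurably. It lies within $2\eta\delta$ of the axis. Otherwise put $x_t=(t,0)$. Write $x_t=(t,y_t)$ and $z_t=z(y_t)$.

Take $\mu=1+\kappa$ and $N=N(t)$. Let $\sigma=\sigma_t$ be the largest dyadic $r\le\delta$ for which $(\mathrm A_r)$ fails or $m(t)>\eta r$. Then Lemma~\ref{lemma:descent} applies, and there are two cases.

If $(\mathrm A_\sigma)$ holds, then $\rho\ge\eta\sigma$ on the whole slice. By Lemma~\ref{lemma:descent}(d), the inner part consists of almost flat discs. So every end has $q=1$, and $\Phi(t,\cdot)$ extends across $|z-z_t|\le\sigma$. There $|\db\Phi|\lesssim N\sigma^{-1-\kappa}$ by~\eqref{eq:jacobi}. We put $\widetilde\Phi_t=\Phi(t,\cdot)$.

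If $(\mathrm A_\sigma)$ fails, we call the slice \textbf{pinched}. Then $h_t:=W(x_t,\sigma)$ satisfies
\begin{equation}\label{eq:height}
h_t\lesssim\min\{N\sigma^{-\kappa},\ \delta^\alpha\}.
\end{equation}
We define $\widetilde\Phi_t$ by capping off each end. On the disc $|z-z_t|\le\sigma$, covered $q$ times and branched at $z_t$, interpolate linearly along rays between $\Phi$ and the constant $y_t'$. The caps have gradient $O(h_t/\sigma)$.

In both cases $|\db\widetilde\Phi_t|\lesssim N|z-z_t|^{-1-\kappa}$ on the branched disc of radius $\frac12$. In the coordinate $\zeta=(z-z_t)^{1/q}$, this reads $|\partial_{\bar\zeta}\widetilde\Phi_t|\lesssim N|\zeta|^{-1-q\kappa}$. Let $f_t$ be the Cauchy transform of $\partial_{\bar\zeta}\widetilde\Phi_t$. Since $0<q\kappa<1$, we obtain
\begin{equation}\label{eq:cauchy}
\widetilde\Phi_t=K_t+f_t,\qquad K_t\text{ holomorphic in }\zeta,\qquad|f_t|\lesssim N|z-z_t|^{-\kappa}.
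\end{equation}

\textbf{Step Two: The branch points.} Fix $t_0$ with $N(t_0)\lesssim D$, and put $\Delta=z_t-z_{t_0}$. Since $|\partial_t\Phi|\lesssim D$ away from the axis, we have
\begin{equation}\label{eq:outer}
|K_t-K_{t_0}|\lesssim N(t)\qquad\text{for }\tfrac15\le|z|\le\tfrac25.
\end{equation}

Suppose first that $\alpha<1$. We claim that $W|\Delta|\lesssim N$. This is trivial unless $N/W$ is small. In that case take an end with $c\neq0$, and write $K_t=\sum_{\nu\ge0}c_\nu(z-z_t)^\nu$. Then $c_\alpha$ is close to $Wc$, and $|c_\nu|\lesssim3^\nu W$. Re-expand $K_t$ about $z_{t_0}$ on the circle of radius $\frac14$. The coefficient of $(z-z_{t_0})^{\alpha-1}$ is $-\alpha c_\alpha\Delta+O(W|\Delta|^2)$. For $K_{t_0}$ this coefficient is zero, so~\eqref{eq:outer} proves the claim.

Suppose next that $\alpha=1$. If every $q$ equals $1$, then $K_t$ is unbranched, and we set $\Delta=0$ in what follows. Otherwise every slice is pinched, and we show that all slices can be given the same center.

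By Lemma~\ref{lemma:descent}(c), $\sigma_t\approx\min\{\delta,(N(t)/W)^{1/(1+\kappa)}\}$. In particular $\sigma_{t_0}\lesssim\sigma_t$. We claim that $|y_t-y_{t_0}|\lesssim\sigma_t$. This is clear if $\sigma_t\approx\delta$. Otherwise $N\sigma^{-\kappa}\approx W\sigma$ for both slices. The radial derivative of the mean of $\Phi$ over a circle is at most $2\sup|\db\Phi|$. Therefore
\[
\fint_{|z-z_t|=1/4}\Phi(t,\cdot)=y_t'+O(W\sigma_t),
\]
and similarly at $t_0$. On the other hand, these two means differ by $W(c+o(1))\Delta+O(D)$. So, with $y=y_t-y_{t_0}$, on every end we have
\[
y'-Wc\,z(y)=O(W\sigma_t)+o(W|y|).
\]
Two of the lines $\{y'=Wcz\}$ make an angle comparable to $W$, and the claim follows.

We may therefore replace $x_t$ by $(t,y_{t_0})$ and $\sigma_t$ by $C\sigma_t$, and cap off again. Estimates~\eqref{eq:height}--\eqref{eq:outer} are unchanged, and now $\Delta=0$.

\textbf{Step Three: A path of holomorphic curves.} Join $K_t$ to $K_{t_0}$ by a path $K^s$, $0\le s\le1$. First translate $K_t$ to $\widehat K_t(z)=K_t(z+\Delta)$, which has the same branch point as $K_{t_0}$. Then interpolate linearly.

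By~\eqref{eq:outer}, Step Two and the maximum principle, $|\widehat K_t-K_{t_0}|\lesssim N$ for $|z|\le\frac14$. On each compact subset of the punctured disc, $\partial K_t=\alpha Wcz^{\alpha-1}+o(W)+O(N)$. Since $\Delta=o(1)$ and $W|\Delta|\lesssim N$, the translation has velocity $\alpha W\Delta\,cz^{\alpha-1}+o(N)$ there.

Put $w=\Phi-K_{t_0}$ and $\xi(t)=-\alpha W\Delta$. Note that $\xi$ is the same for all ends, and that $\xi=0$ if $\alpha=1$. On each compact subset of $\{0<|z|\le\frac14\}$, for large $k$ and all $|t|\le\frac12$, we have shown that
\begin{equation}\label{eq:w}
w=\xi(t)\,cz^{\alpha-1}+O(N|z|^{-\kappa}),\qquad|\xi|\lesssim N.
\end{equation}
Since $c\in\C\times\{0\}$, the two components satisfy
\begin{equation}\label{eq:path}
|\partial_sK_1^s|+|\Phi_1-K^s_1|\lesssim N|z|^{\alpha-1-\kappa},\qquad|\partial_sK_2^s|+|\Phi_2-K_2^s|\lesssim N|z|^{-\kappa}.
\end{equation}
The constants do not depend on the compact subset.

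\subsection{Regularity of the limit}

We prove parts (a) and (b) of Proposition~\ref{prop:blowup}. The norm of $V$ in $L^2(\{|t|,|z|<\frac12\})$ is bounded by a constant depending only on $Q$. We mollify $V$ in $t$. The final estimates will not depend on the mollifier.

Since $\partial_t\Phi=\partial_tw$, we may put the derivative on the mollifier and use~\eqref{eq:w}. Thus the mollified $V$, and each of its $t$-derivatives, has the form
\begin{equation}\label{eq:V}
a(t)\,cz^{\alpha-1}+O(|z|^{-\kappa}),
\end{equation}
with $a(t)$ common to all ends. In particular $V_2=O(|z|^{-\kappa})$, and $\db V_2=O(|z|^{\alpha-1-\kappa})$ by~\eqref{eq:dirac}. As $\alpha>\kappa$, the Cauchy transform of $\partial_{\bar\zeta}V_2$ in $\zeta=z^{1/q}$ is bounded. The remainder is holomorphic and $O(|\zeta|^{-1/4})$, so it is bounded too.

So $V_2$ is a bounded harmonic function off the axis, which has zero capacity. It is therefore weakly harmonic on the branched cover, and this cover is bi-Lipschitz to $\R^3$. We apply the De Giorgi--Nash theorem and take difference quotients in $t$. This gives interior H\"older bounds for $V_2$ and its $t$-derivatives in terms of the $L^2$ norm alone. When $\alpha=1$ the same argument applies to $V_1$, which proves (b).

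When $\alpha<1$, equation~\eqref{eq:dirac} now bounds $\db V_1$ and its $t$-derivatives uniformly. Subtract the Cauchy transform on each slice. By~\eqref{eq:V}, what remains is meromorphic in $\zeta$, with polar part $a(t)cz^{\alpha-1}$. Both the polar part and the regular part are given by contour integrals over $|z|=\frac14$, where all derivatives of $V$ are uniformly bounded. Hence
\begin{equation}\label{eq:Vreg}
V=a(t)\,cz^{\alpha-1}+O(1),\qquad|a(t)c|+|a'(t)c|\lesssim1,
\end{equation}
on compact subintervals of $(-\frac12,\frac12)$. The constants depend only on $Q$ and the subinterval. Since $\fint_{B_r}t^2|z|^{2\alpha-2}\lesssim r^{2\alpha}$, part (a) follows with $a=a(0)$.

\subsection{The energy near the axis}\label{sec:stokes}

It remains to prove strong convergence. Fix a small $\theta>0$. Let $T_\theta$ be the part of $T$ over $|t|<\frac12$ that remains near the axis after cutting every end along $|z|=\theta$. Fix a nonnegative $\chi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$. It suffices to show that
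\begin{equation}\label{eq:goal}
\limsup_{k\to\infty}D^{-2}\int\chi|v|^2\,d\|T_\theta\|\lesssim\theta^{\alpha-2\kappa}.
\end{equation}

Let $\psi(z)$ be a cutoff that vanishes for $|z|\le\theta/2$ and equals $1$ near $|z|=\theta$, with $|\nabla\psi|\lesssim1/\theta$. Let $T'$ be the union, over the ends, of the graphs of $K_{t_0}+\psi w$ on $|z|\le\theta$. Then $T_\theta-T'$ has no boundary in $|t|<\frac12$.

For a $2$-cycle $Z=\partial Y$ in $\C^3$, put $\cV(Z)=\int_Y\Omega$. This equals $\int_Z\Xi$ for any primitive $\Xi$ of $\Omega$. Let $Z_t$ be the slice of $T_\theta-T'$ at $t$. By~\eqref{eq:forms} and Stokes's theorem,
\begin{equation}\label{eq:stokes}
\int\chi|v|^2\,d\|T_\theta\|\le\Big|\int_{T'}\chi\,\Omega\Big|+\int|\chi'(t)|\,|\cV(Z_t)|\,dt.
\end{equation}

On $T'$ we have $\Omega=dz\wedge d(\psi w_1)\wedge d(\psi w_2)$, because $dz\wedge dK_{t_0}=0$. This form is supported in $\theta/2\le|z|\le\theta$, where it is bounded by a constant times
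\[
\big(\theta^{-1}|w_1|+|\db\Phi|\big)|\partial_t\Phi_2|+\big(\theta^{-1}|w_2|+|\db\Phi|\big)|\partial_t\Phi_1|.
\]
By the regularity of $V$, for large $k$ we have $|\partial_t\Phi_2|\lesssim D$ and $|\partial_t\Phi_1|\lesssim D\theta^{\alpha-1}$ on this region, over $\spt\chi$. With~\eqref{eq:w}, the bound becomes $CDN\theta^{\alpha-2-\kappa}$. So the first term on the right of~\eqref{eq:stokes} is $O(D^2\theta^{\alpha-\kappa})$.

For the second term we write $Z_t=Z^1+Z^2+Z^3$, passing from the slice of $T_\theta$ to the slice of $T'$ in three stages.

\emph{Capping off.} The cycle $Z^1$ is zero unless the slice is pinched. In that case it is the inner part $I_t$ minus the caps. Take $\Xi=(y_1-y_1(x_t))\,dy_2\wedge dz$, in the coordinates of any one end. Then $|\Xi|\lesssim h_t$ on $Z^1$, by Lemma~\ref{lemma:descent}(b). Since $\Xi$ has type $(2,0)$, the caps contribute at most $Ch_t\int|\db\widetilde\Phi_t|\lesssim h_tN\sigma^{1-\kappa}$.

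Let $\mathfrak m_t$ be the mass measure of the slice divided by $|\nabla t|$, and put $n(t)^2=\int_{B_1}|v|^2\,d\mathfrak m_t$. By the coarea formula, $\|n\|_{L^2}\le D$. By~\eqref{eq:forms} and Stokes's theorem,
\[
\mathfrak m_t(I_t)\le\int_{I_t}\omega+n^2\lesssim\sigma^2+n^2.
\]
Using~\eqref{eq:forms} again, $|\int_{I_t}\Xi|\lesssim h_t\int_{I_t}|v|\,d\mathfrak m_t\lesssim h_t(\sigma n+n^2)$. Now~\eqref{eq:height} gives
\[
|\cV(Z^1)|\lesssim\delta^{1-2\kappa}N(N+n)+\delta^\alpha n^2.
\]
The integral of this over $t$ is $o(D^2)$.

\emph{Removing the Cauchy transform.} Let $Z^2$ be the difference between the graphs of $K_t+f_t$ and $K_t+\psi f_t$. Along a homotopy of graphs $F_s$, the pullback of $\Omega$ is bounded by a constant times
\begin{equation}\label{eq:homotopy}
|\partial_sF_1|\,|\db F_2|+|\partial_sF_2|\,|\db F_1|.
\end{equation}
For the linear homotopy, this is $O(N^2|z-z_t|^{-1-2\kappa})$ by~\eqref{eq:cauchy}. So $|\cV(Z^2)|\lesssim N^2\theta^{1-2\kappa}$.

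\emph{Moving the holomorphic curve.} The remaining cycle $Z^3$ bounds the homotopy $F_s=(1-\psi)K^s+\psi\Phi$. Over $|z|\le\theta/2$ this is a family of holomorphic curves, so the pullback of $\Omega$ vanishes. On the rest of the disc, $\db F_s=(\Phi-K^s)\db\psi+\psi\db\Phi$. By~\eqref{eq:path}, the quantity~\eqref{eq:homotopy} is $O(N^2\theta^{\alpha-2-2\kappa})$ there. So $|\cV(Z^3)|\lesssim N^2\theta^{\alpha-2\kappa}$.

Since $\|N\|_{L^2}\lesssim D$, these estimates prove~\eqref{eq:goal}. The proof of Proposition~\ref{prop:blowup} is complete. \qed

\section{Proof of the $\ep$-regularity theorem}\label{sec:epreg}

We first exclude branching of degree less than one. We then prove a Liouville theorem, from which the inductive step follows.

\subsection{No branching of degree less than one}\label{sec:nobranch}

\begin{prop}
We have $\alpha=1$.
\end{prop}

\begin{proof}
Suppose $\alpha<1$. In the setting of Proposition~\ref{prop:blowup}, replace $e$ by the unit vector in the direction of $e-(D/W)(a/\alpha)$, where $a$ is regarded as a vector in $\ell$. By~\eqref{eq:strong}, its normal component divided by $D$ converges strongly to $-(V-acz^{\alpha-1})$. Arguing by contradiction, we obtain a constant $C_1=C_1(Q)\ge1$ with the following property. For each $\theta\le\frac18$ there is $\eta>0$ such that
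\[
E(0,\theta r)\le C_1E(0,r)
\]
whenever $(0,r)$ is $\eta$-standard for an optimal $e$.

Choose $\theta$ with $\theta^{\alpha-1}\ge4C_1$. For small $\eta$, Corollary~\ref{cor:standard} then gives $H(0,\theta r)\ge2C_1H(0,r)$, and (S2) holds at $(0,\theta r)$. In particular, the ratio $E/H$ does not increase.

By the definition of $\alpha$, some sequence $T_k\in\cF_Q$ has a homogeneous cylindrical limit $U$ of degree $\alpha$. Since $U$ is branched along its axis, $\rho_{T_k}(0)\to0$. After translations we may assume that $0$ is a core point. Then $(0,1)$ is $\eta_k$-standard with $\eta_k\to0$, by~\eqref{eq:strong}.

Iterate at the radii $r=\theta^i$. Since $H$ is bounded, the iteration must stop, and it can stop only because (S1) fails. At that radius $r_k$ we have $r_k\approx\rho_{T_k}(0)\to0$. Moreover $E\le\eta_kH\to0$ at every radius $\theta^{-i}r_k\le1$. So $r_k^{-1}T_k$ subconverges to a cylinder. This contradicts Lemma~\ref{lemma:cyl}(a) and~\eqref{eq:core}.
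\end{proof}

\subsection{A Liouville theorem}

From now on $\alpha=1$.

\begin{lemma}\label{lemma:slow}
There is $C_1=C_1(Q)$ with the following property. For each $\theta\le\frac18$ there is $\eta>0$ such that $E(x,\theta r;e)\le C_1E(x,r;e)$ whenever $(x,r)$ is $\eta$-standard for $e$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\eta\to0$, normalized so that $(x,r)=(0,1)$. If $D=o(W)$, Proposition~\ref{prop:blowup}(b) gives a contradiction. Otherwise $W\lesssim D\to0$, and we are in case (M2) with linear sheets. By~\eqref{eq:strong}, $v/D$ converges strongly to a constant on each sheet. So $E(0,\theta;e)/D\to1$.
\end{proof}

\begin{lemma}\label{lemma:pin}
In the setting of \S\ref{sec:energy}, let $x=(t,y)$ be core points of $T_k$ with $\rho(x)\to0$ and $|x|\le\frac18$. Then on each end, for each fixed small $s>0$,
\[
\fint_{|z-z(y)|=s}\Phi(t,\cdot)=y'+O(Ds^{1/2})+o(D).
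\]
\end{lemma}

\begin{proof}
Choose $\delta\to0$ so slowly that $\rho(x)+|y|=o(\delta)$ and $D\delta^{-1/2}=o(W)$. Apply Lemma~\ref{lemma:slow} with a dyadic $\theta$ such that $\theta^{-1/2}\ge C_1$. It gives $E(x,r;e)\le CDr^{-1/2}$, provided that $(x,r')$ is $\eta$-standard for all dyadic $r'\in(r,\frac14]$. This holds for $r'\ge\delta$ by convergence to the model. So we may apply Lemma~\ref{lemma:descent} inductively, with $\mu=\frac12$ and $N=CD$, down to the first radius $\sigma<\delta$ at which $(\mathrm A_\sigma)$ or $(\mathrm B_\sigma)$ fails.

If $(\mathrm A_\sigma)$ held, we would have $\eta\sigma<\rho(x)\le2\eta\sigma$. Since $x$ is a core point, this contradicts Lemma~\ref{lemma:descent}(d). So $(\mathrm A_\sigma)$ fails, and $W(x,\sigma)\lesssim D\sigma^{1/2}=o(D)$. The mean over the circle of radius $\sigma$ is therefore $y'+o(D)$. Its radial derivative is $O(Dr^{-1/2})$, by Lemma~\ref{lemma:descent}(a).
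\end{proof}

The next lemma says that if $E$ fails to decay, then the ends separate along the axis.

\begin{lemma}\label{lemma:twostep}
There is $\theta\in(0,\frac1{16})$ with the following property. Suppose that $0$ is a core point of $T_k$, and that $(0,1)$ is $\eta_k$-standard for an optimal $e$, with $\eta_k\to0$. If $E(0,\theta)\ge\theta^{\gamma/2}E(0,1)>0$, then for large $k$:
\begin{enumerate}[(a)]
\item $E(0,\theta^2)\ge\theta^{\gamma/2}E(0,\theta)$;
\item $\rho$ is bounded below on $\{\theta^2\le|x|\le\theta\}$, uniformly in $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may pass to subsequences. Suppose first that $W\lesssim D$. Then we are in case (M2), and $U$ is a sum of linear functions that is not cylindrical. Its only $Q$-point is $0$, which gives (b). Also $E(0,r)/W$ tends to a positive constant independent of $r$, which gives (a).

Now suppose that $D=o(W)$. For $y\in\C^3$, let $Ly$ be the collection of the vectors $y'-Wc\,z(y)$, one for each end. The image $\cR$ of $L$ does not depend on $k$. We have $|Ly|\gtrsim W|y|$, and $y^\perp=Ly+o(|Ly|)$ in $L^2$. Let $d$ be the distance from $V(0,0)$ to $\cR$, in the norm of $L^2(B_1)$. Minimizing over the directions $e+y$ and using Proposition~\ref{prop:blowup}, we get
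\[
\lim_{k\to\infty}E(0,r)/D=d+O(r^\gamma)\qquad\text{for }r\le\tfrac18,
\]
with a constant depending only on $Q$. The hypothesis gives $d\ge\theta^{\gamma/2}-C\theta^\gamma$. For small $\theta$ this implies (a).

If (b) fails, there are core points $(t,y)\to(t_1,0)$ with $\rho\to0$ and $\theta^2\le|t_1|\le\theta$. Apply Lemma~\ref{lemma:pin} to these points and to the origin. The two means differ by
\[
W(c+o(1))z(y)+D\Big(\int_0^{t_1}V(t',0)\,dt'+O(s^\gamma)+o(1)\Big).
\]
Therefore
\[
D^{-1}Ly=\int_0^{t_1}V(t',0)\,dt'+O(s^\gamma+s^{1/2})+o(1)+o(D^{-1}|Ly|).
\]
Letting $k\to\infty$ and then $s\to0$ shows that the integral lies in $\cR$. Dividing by $t_1$ gives $d\le C(Q)\theta^\gamma$. This is a contradiction for small $\theta$.
\end{proof}

\begin{prop}[Liouville theorem]\label{prop:liouville}
If $T\in\cF_Q$ and $E(0,R)\to0$ as $R\to\infty$, then $T$ is a union of planes.
\end{prop}

\begin{proof}
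Suppose not. By Lemma~\ref{lemma:cyl}(a), $T$ is not a cylinder, so $E(0,R)>0$ for large $R$. Move the origin to a core point.

Fix a small $\eta>0$. Conditions (S1) and (S3) hold at $(0,R)$ for all large $R$. Since $R^{-\beta}W(0,R)\to0$, condition (S2) holds for some arbitrarily large $R$. Corollary~\ref{cor:standard}(a) propagates it downwards. Hence $(0,R)$ is $\eta$-standard for all large $R$.

Let $\theta$ be as in Lemma~\ref{lemma:twostep}, and put $R_i=\theta^{-i}$. Call $i$ \emph{good} if $E(0,R_{i-1})\ge\theta^{\gamma/2}E(0,R_i)$. Since $E(0,R_i)\to0$, infinitely many $i$ are good. By Lemma~\ref{lemma:twostep}(a), if $i$ is large and good then $i-1$ is good. So all large $i$ are good, and Lemma~\ref{lemma:twostep}(b) gives $\rho(x)\gtrsim|x|$ for large $|x|$.

Every blow-down of $T$ is cylindrical. Lemma~\ref{lemma:neck}(b) therefore gives $E(0,R)\lesssim R^{-\ep}$ for some $\ep>0$. On the other hand, iterate Lemma~\ref{lemma:slow} with a ratio $\theta'$ so small that $C_1\le(\theta')^{-\ep/2}$. This gives $E(0,R)\gtrsim R^{-\ep/2}$, a contradiction.
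\end{proof}

\subsection{Completion of the induction}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:epreg}]
Suppose the theorem fails at density $Q$. Dilate slowly and recenter. We obtain a blow-up sequence $P_j$ converging to a cylindrical cone of density $Q$, such that $0$ is a core point and $\rho_{P_j}(0)\to0$. Let $r_j\ge\rho_{P_j}(0)$ be the least radius such that
\[
\Theta_{P_j}(0,s)\ge Q-\tfrac12\quad\text{and}\quad E_{P_j}(0,s)\le\ep_0\qquad\text{for all }s\in[r_j,1].
\]
Then $r_j\to0$. By monotonicity, every limit of $s_j^{-1}P_j$ with $s_j\le1$ lies in $\cF_Q$.

Suppose that $r_j\ll s_j\le1$. The tangent cones at $0$ of $\lim s_j^{-1}P_j$ are unions of planes, by Lemma~\ref{lemma:cyl}(c). So they have density $Q$, and the limit is itself a cone.

We claim that this cone is cylindrical. If not, then $E_{P_j}(0,s_j)\ge2\ep$ for some $\ep>0$. Let $s_j'$ be the first radius above $s_j$ at which $E=\ep$. At all scales in $[s_j,s_j']$ the limits are noncylindrical cones. By Lemma~\ref{lemma:cyl}(b), the convergence is smooth away from $0$. Lemma~\ref{lemma:neck}(a) then shows that the limits at $s_j$ and $s'_j$ agree, which is false. Hence $E_{P_j}(0,s_j)\to0$.

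It follows that $T=\lim r_j^{-1}P_j$ satisfies the hypothesis of Proposition~\ref{prop:liouville}. So $T$ is a union of planes. Since $E(0,R)\to0$, these planes have a common direction, and thus $E_{P_j}(0,r_j)\to0$. By the choice of $r_j$, either $r_j=\rho_{P_j}(0)$ or $\Theta_T(0,1)=Q-\frac12$. In the second case, Lemma~\ref{lemma:induct}(a) gives $\rho_{P_j}(0)\approx r_j$. Both cases contradict~\eqref{eq:core}.
\end{proof}

\section{The bubble tree}\label{sec:tree}

Theorem~\ref{thm:epreg} and Lemma~\ref{lemma:cyl} now hold for every $Q$.

\subsection{Construction of the bubble tree}\label{sec:construction}

Consider either $u_j$ or a blow-up sequence, with limit $T$. The curvature scales are defined in $M$ as in $\R^7$. Pass to a subsequence along which they converge locally uniformly, as functions with values in $[0,\infty]$. Let $\cS$ be the zero set of their limit. We may assume that the immersions converge smoothly away from $\cS$.

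\begin{lemma}\label{lemma:finite}
The following hold.
\begin{enumerate}[(a)]
\item Every cone in $\cF$ is regular, and convergence to it is smooth away from the vertex.
\item The densities of the cones in $\cF$ form a finite set $\mathcal D$.
\item The set $\cS$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Away from the vertex, all tangent cones are cylindrical, so Theorem~\ref{thm:epreg} applies.

(b) The links have bounded area. They also have bounded curvature, since otherwise rescaling would give a nonflat cylinder in $\cF$. So they form a smoothly compact family, on which area is locally constant by~\eqref{eq:LS}.

(c) Suppose points $x_i\in\cS$ accumulate at $x$. Rescale about $x$ by $|x_i-x|^{-1}$ and take a diagonal sequence. This is a blow-up sequence converging to a cone, with curvature blowing up at a point of the unit sphere. That contradicts (a). The same argument with blow-downs shows that $\cS$ is bounded.
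\end{proof}

\begin{thm}[Compactness modulo holomorphic bubbling]\label{thm:main}
Let $\varphi_j\to\varphi$ be $\G$-structures on a closed manifold $M$, converging smoothly. Let $u_j\colon\Sigma_j\to M$ be $\varphi_j$-associative immersions of closed $3$-manifolds with bounded volume. If $u_j$ has no edge bubble, then a subsequence converges to a bubble tree, and along this subsequence the $\Sigma_j$ are all diffeomorphic.
\end{thm}

\begin{proof}
The root $T_0$ is the limit current of $u_j$, and $\cS_0$ is given by Lemma~\ref{lemma:finite}. Fix $\epsilon>0$ smaller than the distance between any two elements of $\mathcal D\cup\{0\}$.

\textbf{Step One: Centers and scales.} Suppose a vertex $(T,\cS)$ has been constructed, and work in its coordinates. Let $x\in\cS$ have density $\Theta$. Let $\rho_j$ and $\Theta_j$ denote the curvature scales and density ratios of the approximating immersions. For $y$ in a small closed ball about $x$ containing no other point of $\cS$, put
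\[
r_j(y)=\inf\{r\ge\rho_j(y):\Theta_j(y,r)\ge\Theta-\epsilon\}.
\]
The infimum of $r_j(\cdot)$ is positive and tends to zero. Choose $y_j$ such that $r_j:=r_j(y_j)$ is at most twice this infimum. Then $y_j\to x$. Rescaling about $y_j$ by $r_j^{-1}$ gives the child $(T',\cS')$.

\textbf{Step Two: The neck.} Suppose $r_j\ll s_j\ll1$. By monotonicity, every limit at scale $s_j$ about $y_j$ has all its density ratios about $0$ in $[\Theta-\epsilon,\Theta]$. Its densities at $0$ and at infinity lie in $\mathcal D$, so both equal $\Theta$. It is therefore a cone, and the convergence is smooth away from $0$.

So Lemma~\ref{lemma:neck}(a) applies to the annuli $\{R_jr_j\le|y-y_j|\le R_j^{-1}\}$, however slowly $R_j\to\infty$. Hence all tangent cones of $T$ at $x$ and all blow-downs of $T'$ coincide, and Definition~\ref{defn:tree}(c) holds.

\textbf{Step Three: Termination.} Every point of $\cS'$ has density less than $\Theta$. Otherwise the corresponding points $y$ would satisfy $r_j(y)=o(r_j)$, contrary to the choice of $y_j$. Since $\mathcal D$ is finite, and each vertex has finitely many children, the tree is finite.

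If $T'$ were a cone, its vertex would have density $\Theta$ and so would not lie in $\cS'$. Then $\cS'$ would be empty and $T'$ would be a union of planes. This contradicts $\rho_j(y_j)\le r_j$.

\textbf{Step Four: Topology.} Fix a large $R$. For large $j$, the complement of the necks in $\Sigma_j$ converges smoothly to a disjoint union of compact pieces of the $T_I$. Each neck is the product of a link with an interval. It joins the boundaries of two pieces by a diffeomorphism that is $C^1$-close, and hence isotopic, to an isomorphism of their immersed links. There are only finitely many such isomorphisms. So along a subsequence the $\Sigma_j$ are diffeomorphic.
\end{proof}

\begin{rmk}
The two alternatives exclude each other. If $u_j$ converges to a bubble tree, then $|A|\le C(1+1/d_j)$, where $d_j$ is the distance to the finite set of centers. On an edge bubble, $|A|$ equals a positive constant along a whole line.
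\end{rmk}

\subsection{Smith maps with varying domain}

An immersion $u\colon(\Sigma,[g])\to M$ is an associative Smith map exactly when it is associative and conformal. Its $3$-energy $3^{-3/2}\int|du|^3\,\vol_g$ is then its volume~\cite{CKM}.

\begin{thm}[Smith maps with varying domain]\label{thm:smith}
Let $u_j\colon(\Sigma_j,[g_j])\to(M,\varphi_j)$ be associative Smith immersions of closed $3$-manifolds. Suppose that their $3$-energies and the invariants $\mathcal C(\Sigma_j,[g_j])$ are bounded. Then the $\Sigma_j$ have finitely many diffeomorphism types, and a subsequence converges to a bubble tree. Each component of the link of each neck is a great sphere, a Bor\r{u}vka sphere, or a finite cover of the Harvey--Lawson torus.
\end{thm}

\begin{proof}
By conformal invariance we may use the induced metrics. The product of $\R$ with a connected surface has vanishing Cotton tensor exactly when the surface has constant curvature. If the curvature is not constant, the integral of $|\mathrm{Cot}|$ over the product is infinite.

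The curve $\Gamma$ in an edge bubble has infinite area and finite nonzero total curvature. So its curvature is not constant, and Fatou's lemma shows that there is no edge bubble. Theorem~\ref{thm:main} therefore applies to every subsequence.

The cone over a link $L$ of a neck is conformal to $\R\times L$, and it is a smooth limit of rescalings away from the vertex. By Fatou's lemma again, each component of $L$ has constant Gauss curvature. It is an almost complex curve in the nearly K\"ahler $S^6$, so by Sekigawa's theorem~\cite{Se} this curvature is $1$, $\frac16$ or $0$.

We now use the classification of minimal surfaces of constant curvature in spheres~\cite{Br}. In the first two cases the component is a great sphere or a Bor\r{u}vka sphere. In the third case it lies in an equatorial $S^5$, so it is a flat special Legendrian torus. Such a torus covers the link of the Harvey--Lawson cone; see~\cite{BVW}.
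\end{proof}

\end{document}
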